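# Random walk on critical FK planar maps converges to Liouville Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $q\in[0,4)$ we prove that simple random walk on the infinite critical Fortuin–Kasteleyn planar map converges, in the quenched sense and with its natural clock, to Liouville Brownian motion on the corresponding quantum cone. Tutte embeddings of macroscopic discs in the map converge to Liouville quantum gravity. Effective conductances of annuli converge, without normalization, to their conformal values.

## 1. Introduction

### 1.1 Previous results

Critical FK planar maps have long been conjectured to converge, when conformally embedded, to Liouville quantum gravity (LQG). Sheffield [S] encoded them by a non-Markovian walk and showed that this walk converges to the Brownian motion that encodes SLE-decorated LQG [DMS]. Gwynne, Mao and Sun [GMaS] and Gwynne and Sun [GS] added cone times, local estimates and the finite-volume case. These theorems concern the encoding. They do not identify the conformal structure of the map.

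Conformal convergence is known for other models.

- For mated-CRT maps, which are built from the continuum, Gwynne, Miller and Sheffield [GMS1] treated the Tutte embedding. Berestycki and Gwynne [BG] obtained Liouville Brownian motion.
- For uniform triangulations, Holden and Sun [HS] treated the percolation-based Cardy embedding.
- For spanning-tree-weighted maps ($q=0$), Holden [H] recently proved convergence of the Tutte embedding, and of the walk modulo time parametrization. Holden and Yu [HY] treated circle packing and uniformization.

The method of [H] uses a logarithmically accurate coupling of an i.i.d. encoding walk with Brownian motion. That paper notes that maps without an i.i.d. encoding need significant new ideas, and it lists convergence to Liouville Brownian motion as a future direction.

We treat all $q\in[0,4)$, including uniform maps ($q=1$) and FK-Ising maps ($q=2$). To our knowledge the results are new for every $q>0$, and the time-parametrized limit is also new for $q=0$.

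### 1.2 Model and results

Let $p=\sqrt q/(2+\sqrt q)$, and define $\gamma\in[\sqrt2,2)$ by $q=2+2\cos(\pi\gamma^2/2)$. Let $X=(X_i)_{i\in\mathbb Z}$ be i.i.d. letters. Hamburgers and cheeseburgers have probability $1/4$ each, the two corresponding orders have probability $(1-p)/4$ each, and flexible orders have probability $p/2$. An order consumes the freshest available burger of its type, or of either type if it is flexible. Almost surely every letter is matched.

Let $v(i)$ and $v^*(i)$ be the indices of the freshest unconsumed hamburger and cheeseburger after step $i$. The infinite FK map $M$ [S, C] has the hamburgers as vertices, and each matched pair $\{i,j\}$ is an edge from $v(i)$ to $v(j)$. Its root is $v(0)$, and $\deg x=\#\{i:v(i)=x\}$. The same rule with $v^*$ gives the dual map $M^*$. Letter $i$ corresponds to a triangle whose corners are the three distinct elements among $v(i-1),v(i),v^*(i-1),v^*(i)$. These triangles tile a plane in which $M$ and $M^*$ are drawn.

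Let $W$, with $W_0=0$, record the net numbers of the two burgers. Its coordinates are the contour functions of spanning trees of $M$ and $M^*$. The path $Z^n_t=n^{-1/2}W_{nt}$ converges in law to a correlated Brownian motion $Z=(L,R)$.

By [DMS], $Z$ encodes a $\gamma$-quantum cone $h$ and an independent space-filling $\mathrm{SLE}_{16/\gamma^2}$ curve $\eta$. We use the circle-average embedding and parametrize $\eta$ by the LQG area measure $\mu$, with $\eta(0)=0$. Take **any** couplings in which $Z^n\to Z$ locally uniformly in probability. Put
$$\phi_n(x)=\eta(x/n)$$
on vertices, and extend affinely to triangles.

Let $S$ be simple random walk on $M$. Let $\mathcal B$ be Liouville Brownian motion from $0$ [GRV, B], that is, standard Brownian motion time-changed by the additive functional with Revuz measure $\mu$.

**Theorem A.** *The following hold in probability as $n\to\infty$. Laws are conditional on the word and on $(h,\eta)$.*

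1. *Uniformly over starting vertices in a compact set, the law of $\phi_n(S)$, stopped on leaving a large disc, approaches that of Brownian motion modulo time parametrization.*
2. *Started from the root, $(\phi_n(S_{\lfloor nt\rfloor}))_{t\ge0}$ converges in law to $(\mathcal B_{2t})_{t\ge0}$, locally uniformly.*
3. *The effective conductance between $\phi_n^{-1}(\overline{B(z,r)})$ and $\phi_n^{-1}(\mathbb C\setminus B(z,r'))$ tends to $2\pi/\log(r'/r)$.*

Let $C_n$ be a simple cycle of $M$ surrounding the root, with vertices $y_1,y_2,\dots$ in order. The *Tutte embedding* $\Psi_n$ of the enclosed map sends $y_j$ to $e^{2\pi i p_j}$, where $p_j$ is the probability that the walk from the root first hits $C_n$ in $\{y_1,\dots,y_j\}$. It is discrete harmonic inside. It depends only on the enclosed map and its marked vertices.

**Theorem B.** *Let $D\ni0$ be a Jordan domain. Suppose that, for suitable parametrizations, $\phi_n\circ C_n$ converges uniformly in probability to $\partial D$, traced counterclockwise from $\xi$. (Such cycles exist, for example, when $D$ is a disc.) Let $\Psi:D\to\mathbb D$ be conformal with $\Psi(0)=0$ and $\Psi(\xi)=1$, extended continuously to $\mathbb C$. Then*
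$$\max|\Psi_n-\Psi\circ\phi_n|\to0\quad\text{in probability.}$$
*In particular, if $\mu(\partial D)=0$, then $n^{-1}\sum_x\deg(x)\,\delta_{\Psi_n(x)}$ converges to the LQG measure $\Psi_*(\mu|_D)$.*

We do not treat graph distances, maps of fixed finite size, or $q=4$.

### 1.3 Method

We define a number $a(m)$ that measures the resistance across a seam between two blocks of about $m$ letters, *in the worst case over all ways of gluing the blocks*. The worst case restores exact independence between disjoint blocks.

Normalized by these numbers, the discrete energy converges to a constant times the Dirichlet integral. If $a$ were unbounded, self-duality would force this constant to vanish. Resistances across seams would then be $o(a)$, contradicting the definition of $a$. So $a$ is bounded, and self-duality makes the constant one.

The last step follows the classical duality argument of Keller [K] and Dykhne. We also use standard $\Gamma$-convergence arguments [DM], and the idea from [GM] of surrounding every point by a good annulus at one of many scales.

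## 2. Known inputs

Constants $c,C>0$ depend only on $q$ and may change from line to line. The *own path* of a block of letters is its burger-count path, ignoring flexible orders not matched inside the block. It depends only on the block.

**(I1) The word** [S, Theorem 2.5, Lemma 3.13], [GMaS, Corollary 6.2]. We have $Z^n\Rightarrow Z$, and $b^{-1/2}\max_{0\le i\le b}|W_i|$ has an exponential tail, uniformly in $b$. For some $\nu<1/2$, a block of length $b$ has more than $b^\nu$ unmatched flexible orders with superpolynomially small probability. Their number bounds the difference between the own path and the increments of $W$.

**(I2) Topology** [DMS], [GHM, §6]. For $s\le t$ put $d_L(s,t)=L_s+L_t-2\min_{[s,t]}L$. Call $(s,t)$ an *$L$-chord* if $s<t$ and $d_L(s,t)=0$, and similarly for $R$.

The curve $\eta$ is continuous, proper and onto. Its fibres are the classes of the equivalence relation generated by chords. A fixed point is a.s. hit once. For a nondegenerate interval $I$, the interior $\Omega_I$ of $\eta(I)$ is nonempty, and it consists of the points whose preimages all lie in the interior of $I$. The path $Z$ determines $(h,\eta)$ up to rotation. Exchanging $L$ and $R$ reflects the surface.

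**(I3) Seams** [DMS, MS]. Let $\lambda^L_u(x)$ be the image of the $L$-chord straddling $u$ at height $L_u-x$, and define $\lambda_u^R$ likewise. These two curves form the common boundary of $\eta((-\infty,u])$ and $\eta([u,\infty))$. For fixed $u$ they are flow lines parametrized by quantum length. They are locally simple for $x>0$, though not necessarily simple.

For fixed $u$ and $x>0$, a.s. no other chord ends at either endpoint of the chord defining $\lambda_u^L(x)$. (The endpoints are first passage times. Apply the strong Markov property on one side, and Blumenthal's law for the reversed path on the other.) So this point has exactly two preimages. The same holds for $R$.

**(I4) Locality** [MS], [GMS2, §2]. The unparametrized curve $\eta$ is invariant in law under translations, rotations and dilations. It is a function of a whole-plane GFF $h^{IG}$, viewed modulo a fixed period and independent of $h$. Its segments in an open set are determined by $h^{IG}$ in that set. Quantum lengths and areas are then determined locally by $h$.

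On $\mathbb D$, $h$ is a whole-plane GFF minus $\gamma\log|\cdot|$. Near any $z$ with $|z|\notin\{0,1\}$, its law is absolutely continuous with respect to that of a GFF.

**(I5) Scaling and estimates** [DMS], [GHS, Appendix A], [GMS2, §2]. There are random radii $\varrho_b$, $b\in\mathbb R$, with $\varrho_0=1$, such that multiplying time by $4^b$, $Z$ by $2^b$ and space by $1/\varrho_b$ preserves the law of the surface. The variables $\log(\varrho_b/\varrho_{b+1})$, $b\in\mathbb Z$, are positive and i.i.d. with an exponential tail. For $T\ge2$, outside probability $CT^{-c}$:

- $\eta^{-1}(B(0,3))\subset(-T,T)$;
- $|\eta(s)-\eta(t)|\le T^C|s-t|^c$ on $[-T,T]$;
- $r^C\le\mu(B(z,r))\le r^c$ for $r\le1/T$ and $|z|\le3/4$.

The first two bounds are the usual unit-disc estimates combined with scaling.

**Reductions.** Theorem A does not depend on the coupling. To see this, glue two couplings along the word. The two Brownian motions are close in probability. By Lusin's theorem, so are their curves, measures and Liouville Brownian laws, up to rotation. By scaling we may also assume that **$n$ is a power of 4**. Finally, it suffices to prove the conclusions along a subsequence of any given sequence.

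We say that a vertex or path lies in a planar set when its image under $\phi=\phi_n$ does. We write $E(u)=\sum_e(\nabla u(e))^2$, and $E(u;U)$ for the sum over edges in $U$. We write $\operatorname{Cap}(z;r,r')$ for the conductance in Theorem A(3), in either graph.

## 3. The embedding respects topology

Fix $\Lambda\ge1$ and $T_0$ with $\eta^{-1}(B(0,3\Lambda))\subset(-T_0,T_0)$. Take $T$ such that, in both $[-T,-T_0]$ and $[T_0,T]$, each of $L,R$ falls at least $1$ below its minimum on $[-T_0-1,T_0+1]$. Set
$$\Delta=n^{-1/2}+\sup_{[-T,T]}|Z^n-Z|,$$
$$\omega=\sup\{|\eta(s)-\eta(t)|:\ s,t\in[-T,T],\ (d_L\wedge d_R)(s,t)\le20\Delta\},$$
and $\varepsilon=100\omega$. By compactness, $\varepsilon\to0$ as $\Delta\to0$.

**Lemma 3.1.** *Suppose $\Delta,\varepsilon<1/10$.*

*(a) For $|i|\le nT_0$, triangle $i$ lies within $\omega$ of $\eta(i/n)$. No other triangle has a corner in $B(0,2\Lambda)$. Every point of this disc is within $2\omega$ of a vertex of each graph.*

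*(b) Let $K\subset B(0,3\Lambda/2)$ be compact and connected. Any two vertices of $M$ in $K$ are joined in $M$ within distance $10\omega$ of $K$. The same holds for $M^*$ and for the triangulation.*

*(c) For each vertex $x$ in $B(0,1.2\Lambda)$ there is an integer $d_x\ne0$ such that every closed walk $\Gamma$ in $B(0,\Lambda)\setminus B(\phi(x),\varepsilon)$ satisfies*
$$\operatorname{wind}(\phi\circ\Gamma,\phi(x))=d_x\operatorname{wind}(\Gamma,x).$$

In particular, a simple cycle in $B(z,r)\subset B(0,\Lambda)$ surrounds only vertices in $B(z,r+\varepsilon)$.

*Proof.* (a) The choice of $T$ ensures that the relevant burgers are produced and consumed in $[-nT,nT]$. Two visits to one vertex are at discrete tree distance zero. Rescaled discrete tree distances differ from $d_L,d_R$ by at most $4\Delta$. The claims follow.

(b) Consider the subgraph of the triangulation induced by the vertices within $2\omega$ of $K$. Assign to $t\in\eta^{-1}(K)$ the component containing triangle $\lceil nt\rceil$. This assignment is locally constant. It agrees at the two ends of a chord, because the discrete tree geodesic between them stays within $\omega$ of their common image. By (I2) it descends to a locally constant function on $K$, so it is constant. To obtain a path in $M$, replace each dual vertex by a detour around its face.

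(c) It suffices to treat simple counterclockwise cycles. The triangles with $|i|>nT_0$ form two unbounded connected sets missing $\Gamma$, so they are outside it. By (b), every preimage of $\phi(x)$ in the remaining triangles is joined to $x$ within $B(\phi(x),20\omega)$. Thus, if $x$ is outside $\Gamma$, then $\phi$ omits $\phi(x)$ inside $\Gamma$, and both sides vanish.

By (b) there is a closed walk, and hence a simple counterclockwise cycle $\Gamma_0$, with nonzero winding $d_x$ in the annulus of radii $30\omega$ and $70\omega$ about $\phi(x)$. By the preceding argument it surrounds $x$ and all those preimages. If $\Gamma$ surrounds $x$, it surrounds $\Gamma_0$ by (b). Then $\phi$ omits $\phi(x)$ between the two cycles, so their windings agree. ∎

Let $\mathcal A_n(\delta)$ be the event that:

- $n^{-1/2}\le\delta$, and $|Z^n-Z|\le\delta$ on $[-1/\delta,1/\delta]$;
- every block in $[-n/\delta,n/\delta]$ has at most $\delta\sqrt n$ unmatched flexible orders;
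- Lemma 3.1 applies with $\Lambda=1$ and $\varepsilon\le\delta$.

For fixed $\delta$, its probability tends to one whenever $Z^n\to Z$.

## 4. Continuum geometry

### 4.1 Sockets and bridges

A *socket* is a triple of nondegenerate compact time intervals $(I,A,J)$ with $A,J\subset I$. It is *valid* if
$$\eta(A)\cup(\eta(J)\cap\Omega_I)\quad\text{lies in one component of }\Omega_I.$$
Think of $\eta(A)$ as a terminal inside the cell $\eta(I)$, and of $\eta(J)$ as a port on its boundary.

Validity depends only on the increments of $Z$ on $I$. Indeed, $\Omega_I$ is the quotient of those times whose chord class within $I$ contains no running minimum of $L$ or $R$, seen from either end of $I$.

Validity survives shrinking $A$ or $J$. It also survives enlarging $I$, because $\eta(J)\cap\Omega_I$ is dense in $\eta(J)$.

Let $I^\delta$ be $I$ with length $\delta$ removed from each end. A socket is *$\delta$-robust* if $(I^\delta,A,J)$ is a valid socket and $|A|,|J|\ge3\delta$. Rounding its intervals inward to any grid of mesh at most $\delta$ then gives a valid socket.

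A *bridge* of mesh $\tau\in\{1,4^{-1},4^{-2},\dots\}$ is a pair of sockets $(I,A,J)$ and $(I',A',J')$, with endpoints in $\tau\mathbb Z$, such that $I,I'$ have disjoint interiors. It is valid if both sockets are. Its *size* is $\max(|I|,|I'|)/\tau$.

When $J$ precedes $J'$, the quantum length of $\eta(J)\cap\eta(J')$ is
$$\ell(J,J')=\sum_{H\in\{L,R\}}\Big(\min_{[\max J,\,\min J']}H-\max(\min_JH,\min_{J'}H)\Big)^+.\tag{4.1}$$
The same formula with $W$ counts the matches between two blocks.

A family of $k$ bridges is *$N$-admissible* if:

- their sizes are at most $N$;
- their $2k$ intervals $I,I'$ lie in $[-4^k,4^k]$, have disjoint interiors, and are paired without crossings;
- at most $Nk$ four-adic intervals of length at most $4^k$ contain the first mesh interval of one of these $2k$ intervals.

### 4.2 Sockets along a seam

Let $z=\lambda_u^L(x)$ with $u,x$ fixed, and let $s<u<t$ be its preimages. By (I3), near $z$ the boundary between past and future is a simple arc. By the Schoenflies theorem, $z$ has arbitrarily small neighbourhoods $U$ that this arc splits into two connected sets. Both the past and the future accumulate at $z$, so each contains one side. Hence:

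> **(4.2)** If $I$ contains $s$ or $t$ in its interior and lies on one side of $u$, then $U\cap\Omega_I$ is connected for all sufficiently small such $U$.

Let $t(x)$ be the first passage time of $L$ to $L_u-x$ after $u$. Given $\delta_1$, put $\delta=\delta_14^{-j}$. Call scale $j$ *available at depth $x$* if:

- $t(x+\frac54 2^{-j})-t(x)\le4^{-j}/\delta_1$;
- $[t(x+\frac342^{-j}),t(x+\frac542^{-j})]$ contains a $\delta$-robust socket such that $J^\delta$ contains $t(y)$ whenever $|y-x-2^{-j}|\le\sqrt\delta$.

Make the same definition backward from $u$.

**Lemma 4.1.** *There is $\delta_1\in4^{-\mathbb N}$ such that, for each $u$ and each direction, a.s. for Lebesgue-a.e. $x$, the available scales have density at least $0.9$.*

*Proof.* By (4.2), the probability of availability tends to one as $\delta_1\to0$. It does not depend on $x$ or $j$. Apply the ergodic theorem for Brownian scaling after $t(x)$, and then Fubini's theorem. ∎

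### 4.3 Rings around every point

Let $\mathbb A=\{r/8<|w-z|<r\}$, with middle part $\mathbb A'=\{r/4\le|w-z|\le r/2\}$. A *ring* in $\mathbb A$ is a cyclic sequence of valid bridges of a common mesh $\tau$. The $l$-th bridge has sockets $(I_l,A_l,J_l)$ and $(I_{l+1},A_{l+1},J'_{l+1})$, and we require:

- $\ell(J_l,J'_{l+1})\ge2\sqrt\tau$;
- each $\eta(I_l)$ lies in $\mathbb A'$ and has diameter at most $r/100$;
- the polygon with vertices $\eta(\min A_l)$ has nonzero winding about $z$.

Write $\mathbb A_i$ for the annulus about $z$ with $r=8^{-i}$.

**Lemma 4.2.** *There is $N$ such that, for $k\ge2$, the following holds outside probability $Ce^{-ck}$. For every $z\in8^{-6k-3}\mathbb Z^2\cap B(0,0.6)$, there are $2k$ indices $i\in[k,6k)$ for which $\mathbb A_i$ has a ring of at most $N$ bridges, with mesh in $[e^{-Ck},e^{-ck}]$. Every choice of one bridge from each of these rings contains an $N$-admissible family of $k$ bridges.*

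*Proof.* **Step 1: a local event.** Put $\delta=\mu(\mathbb A)/N_1$. Call $\mathbb A$ *good* if both of the following hold.

- At most $N_1$ components of $\eta^{-1}(\mathbb A)$ meet $\eta^{-1}(\mathbb A')$.
- There is a cyclic configuration as in the definition of a ring, of length at most $N_1$, with arbitrary real endpoints, $\delta$-robust sockets, and $\ell(J_l^\delta,(J'_{l+1})^\delta)\ge2\sqrt\delta$.

Rounding then gives a ring of mesh in $(\delta/4,\delta]$, with bridges of size at most $4N_1$. Goodness is determined by $h$ modulo constants and by $h^{IG}$, both restricted to $\mathbb A$.

We claim that a fixed annulus is a.s. good for all large $N_1$. Cover it by finitely many cells $\eta(I)$ from a fine deterministic time grid. Let $\mathcal S$ be the union of the seams issuing from their endpoints. Call a point at positive rational depth on one of these seams *typical*. By (I3), $\mathcal S$ is a single arc near each typical point, since all seams through that point coincide near it.

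Let $K$ be the closed set of points of $\mathcal S$ near which $\mathcal S$ is not an open arc. Apart from finitely many points, $\mathcal S$ is a countable union of compact simple subarcs of seams. Each meets $K$ in a totally disconnected set. Thus $K$ has topological dimension zero and separates no planar domain [HW]. So there is a closed curve in $\{0.3r<|w-z|<0.45r\}$ that winds once around $z$ and avoids $K$.

Each point of this curve has a neighbourhood that either misses $\mathcal S$ or is split in two by an arc containing typical points. Following the curve gives a finite cyclic sequence of components $O_l$ of sets $\Omega_{I_l}$. Consecutive components lie on the two sides of a typical point.

Choose $A_l$ with $\eta(A_l)\subset O_l$. Choose the ports to be small intervals around the preimages of the typical points. The shared lengths are positive, and the sockets are valid by (4.2). They are robust for small $\delta$, because $\Omega_{I^\delta}$ increases to $\Omega_I$ and eventually agrees with it near the ports. This proves the claim.

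By local absolute continuity, the claim also holds when $h$ is a whole-plane GFF. For that field, the probability of goodness is independent of $z,r$ and tends to one as $N_1\to\infty$.

**Step 2: many good scales.** First let $h$ be a whole-plane GFF. For indices $i$ in one residue class modulo 3, let $f_i\ge0$ depend on the two fields in $\mathbb A_i\cup\mathbb A_{i+1}$, with $h$ taken modulo constants. Then
$$\mathbb E\prod f_i\le\prod C\|f_i\|_2.\tag{4.3}$$

To prove this, use log-polar coordinates. The circle average is a Brownian motion, and the Fourier modes of order $m$ are independent Ornstein–Uhlenbeck processes with correlation $e^{-m|t|}$. Modulo constants, the Gaussian spaces of two of our regions that are $j$ places apart therefore have correlation at most $8^{-j}$. So the joint covariance is at most twice its block-diagonal part. Under this condition the Gaussian Hölder inequality [CDP, Theorem 1] gives $\mathbb E\prod f_i\le\prod\|f_i\|_2$.

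It remains to include the additive constants of $h^{IG}$ modulo its period. The circle-average increments across the gaps are independent Gaussians. Hence these constants have conditional joint density at most $C$ per region with respect to independent uniform variables. This proves (4.3).

Apply (4.3) to indicators of failure. Apply it also to a small power of $\exp|\log(\mu(\mathbb A_i)/\mu(\mathbb A_{i+1}))|$, using the small positive and negative moments of LQG mass. For any $B$, we can then choose $N_1$ and $C_1$ so that, outside probability $Ce^{-Bk}$, at most $2k$ of the $5k$ annuli fail to be good and
$$\sum_{k\le i<6k}\Big|\log\frac{\mu(\mathbb A_i)}{\mu(\mathbb A_{i+1})}\Big|\le C_1k.\tag{4.4}$$

Now add the drift $-\gamma\log\max(|w|,8^{-7k})$ on $\mathbb D$. It has Dirichlet energy $O(k)$, so its Radon–Nikodym derivative has $L^2$ norm $e^{O(k)}$. A large $B$ absorbs this factor and the union bound over $z$.

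The truncation of the drift affects at most two annuli for each $z$. By (I5) we may assume that $e^{-Ck}\le\mu(\mathbb A_i)\le e^{-ck}$ and $\eta^{-1}(\mathbb D)\subset[-4^k,4^k]$. So on the cone, each $z$ has $2k$ good annuli and satisfies (4.4) with a larger $C_1$.

**Step 3: admissibility.** Choose one bridge from each ring. Each is spanned by $L$-chords or by $R$-chords with a positive-length set of heights. Keep $k$ bridges with the same letter. Chords of one letter at different heights do not cross, so the pairing is non-crossing.

Fix a four-adic length $s$. Only annuli with $\mu(\mathbb A_i)\le4N_1s$ contribute intervals of length $s$ to the admissibility count. Divide their indices into maximal runs of consecutive integers. Trim each run to its first and last good index.

Consider the annulus formed by one run. Every component of its preimage that contains a bridge interval must reach the middle part of the first or last annulus of the run. There are at most $2N_1$ such components. Together they meet at most $4N_1+\sum_{\rm run}\mu(\mathbb A_i)/s$ grid intervals of length $s$.

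Now sum over the $O(k)$ relevant lengths $s$. By (4.4), the total number of runs is $O(k)$. Each annulus contributes a bounded geometric series to the remaining sum. So the total count is $O(k)$. ∎

Fix $N$ as in this lemma, with $N\ge100\delta_1^{-2}$. From now on, bridges have size at most $N$.

## 5. Resistance of bridges

Consider a bridge of mesh $\tau$ with $m=n\tau\ge1$. Its intervals specify two blocks of letters. An *environment* is any fully matched bi-infinite word, with $v$ and $v^*$ defined, such that:

- it contains these two blocks in their given order, with an arbitrary gap;
- at least $\sqrt m$ letters of the sub-block $J$ are matched to letters of the sub-block $J'$.

In an environment, the *bridge graph* consists of the edges having a letter in either block. Write $V(I)$ for the vertices $v(i)$ visited during $I$, and $V(I^c)$ for those visited outside its interior.

An *anchor* for $(I,A)$ is either $V(A)$, or a path with vertices in $V(I)$ from $V(A)$ to a vertex within graph distance one of $V(I^c)$. Every path from $V(A)$ to $V(I^c)$ contains an anchor. Make the same definitions in the dual.

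Let $Y$ be the least number with the following property. In every environment, in either graph, for any anchors of the two sockets and any edge weights $\rho\ge0$, some path in the bridge graph joins the anchors and has
$$\rho\text{-length}\le\sqrt Y\,\|\rho\|_{\ell^2(\text{bridge graph})}.$$
Thus $Y$ is a worst-case effective resistance, and **it depends only on the two blocks**. The sets $V(I)$ and $V(I')$ are connected and adjacent, so $Y\le2Nm$.

Bridges have finitely many *shapes*, up to scaling and separate translation of the two sockets. For each shape, let $\mathcal G$ be the Borel set of pairs of Brownian paths that make it valid.

Given $\epsilon_*>0$, choose a compact $\mathcal K\subset\mathcal G$ and $\beta>0$ such that $\mathcal G\setminus\mathcal K$ and $\mathcal K^{2\beta}\setminus\mathcal G$ both have Wiener measure below $\epsilon_*/2$. Here $\mathcal K^{2\beta}$ is the uniform $2\beta$-neighbourhood. Two blocks *conform* if their own paths, diffusively rescaled by $m$, are within $\beta$ of $\mathcal K$.

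For $m$ a power of 4, let $a(m)$ be the least $a\ge1$ such that, for every shape, independent random blocks satisfy
$$\mathbb P(\text{the blocks conform and }Y>a)\le\epsilon_*.\tag{5.1}$$

Call a bridge *bad* if its rescaled Brownian increments lie in $\mathcal G\setminus\mathcal K$, or if its blocks conform and $Y>a(n\tau)$. A valid bridge that is not bad has $Y\le a(n\tau)$, as soon as its rescaled own paths are within $\beta$ of the Brownian ones.

**Lemma 5.1.** *If $\epsilon_*$ is small enough, then in any coupling, the probability that some $N$-admissible family of $k$ bridges is entirely bad is at most $e^{-k}$.*

*Proof.* The intervals counted in the definition of admissibility form at most two rooted subtrees of the 4-ary tree, with at most $Nk$ nodes. A family is specified by these trees, a subset of their nodes, a non-crossing pairing and $k$ shapes. So there are at most $C(N)^k$ families.

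Each of the two kinds of badness, taken separately, is independent across bridges with disjoint intervals. A given family is therefore entirely bad with probability at most $2^{k+1}\epsilon_*^{k/2}$. ∎

Fix such an $\epsilon_*$.

**Proposition 5.2.** *In any coupling, outside probability $Ce^{-ck}$, the event $\mathcal A_n(e^{-Ck})$ implies the following. Every point of $\overline{B(0,1/2)}$ lies in a disc $B(z,r/100)$ with $8^{-6k}\le r\le8^{-k}$ such that, in both graphs,*
$$\operatorname{Cap}(z;r/10,r)\le C\max_{m\le e^{-ck}n}a(m).$$

*Proof.* By Lemmas 4.2 and 5.1, every grid point $z$ has a ring with no bad bridge. On $\mathcal A_n(e^{-Ck})$ the blocks of its bridges conform, and by (4.1) the actual word is an environment for each of them. So each has $Y\le a$, where $a$ is the maximum in the statement.

Given weights $\rho$, join $V(A_1)$ to $V(A_2)$ by a path of length at most $\sqrt a\|\rho\|$. This path contains anchors for $(I_1,A_1)$ and $(I_2,A_2)$. Join the second anchor to $V(A_3)$, and continue around the ring. At the last step, join to the anchor for $(I_1,A_1)$ in the first path.

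The union contains a closed walk with the winding number of the ring. Hence it contains a simple cycle of nonzero winding and of length at most $N\sqrt a\|\rho\|$. By Lemma 3.1, this cycle separates $\overline{B(z,r/10)}$ from the exterior of $B(z,r)$.

Take $\rho$ to be the absolute gradient of the equilibrium potential in the dual graph. Then $\|\rho\|^2=\operatorname{Cap}$, and the length of the cycle is at least the total current, which is also $\operatorname{Cap}$. So $\operatorname{Cap}\le N^2a$. The same argument applies with the graphs exchanged. ∎

## 6. The limiting energy

Take a sequence $n\to\infty$ and numbers $a_n$ with $a(m)\le Ca_n$ for all $m\le n$. Put $\mathcal E_n=E/a_n$. Write $u_n\to f$ when $\sup|u_n-f\circ\phi_n|\to0$.

For $I=[t,t+\tau]$, consider the block of $\lfloor n\tau\rfloor$ letters after index $\lfloor nt\rfloor$. A vertex is *interior* to the block if both letters of every incident edge lie in the block. The block determines these vertices and their incident edges. For large $n$, all vertices in a given compact subset of $\Omega_I$ are interior.

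For $g\in C[0,\tau]$ and $\epsilon>0$, let $e_n^I(g,\epsilon)\in[0,\infty]$ be the infimum of $\mathcal E_n(u)$ over functions supported on interior vertices such that $|u(v(\lfloor nt\rfloor+i))-g(i/n)|\le\epsilon$ along the block. This depends only on the block.

Pass to a subsequence and a Skorokhod representation on which the following converge a.s.:

- the paths $Z^n$, and the rescaled maximal counts of unmatched flexible orders;
- the variables $e_n^I(g,\epsilon)$ in both graphs, for rational $I,\epsilon$ and a countable dense set of $g$;
- for each bridge, the indicator that its blocks conform and $Y>a(n\tau)$.

Construct $(h,\eta)$ from $Z$ with an independent uniform rotation. Lemma 3.1 then holds on every disc, with $\varepsilon\to0$. Define
$$F_I(g)=\sup\{\lim_n e_n^I(g',\epsilon):\|g-g'\|_\infty<\epsilon\},$$
and put $F(f)=F_I(f\circ\eta(t+\cdot))$ for $f\in C_c(\Omega_I)$.

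Replacing $u$ by $\operatorname{sign}(u)(|u|-\epsilon)^+$ lowers its energy. So approximations of $f$ may be taken to be supported in $\operatorname{supp}f$. With a diagonal argument, this shows that $F$ is the $\Gamma$-limit of $\mathcal E_n$. That is, $u_n\to f$ implies $\liminf\mathcal E_n(u_n)\ge F(f)$, also along subsequences, and some sequence $u_n\to f$ has $\mathcal E_n(u_n)\to F(f)$. When $F(f)<\infty$, we call the latter a *recovery sequence*. In particular, $F$ is independent of $I$ and lower semicontinuous.

**Proposition 6.1.** *There is a deterministic $\sigma\in[0,\infty)$, the same for both graphs, such that a.s.*
$$F(f)=\sigma\int|\nabla f|^2\qquad(f\in C_c\cap H^1).$$
*Each $\psi\in C_c^\infty$ has a recovery sequence $\psi_n$, supported within $o(1)$ of its support, whose energy measures converge to $\sigma|\nabla\psi|^2dz$. If $w_n\to w\in C\cap H^1_{\rm loc}$ uniformly near $\operatorname{supp}\psi$, with bounded $\mathcal E_n$-energy there, then*
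$$\mathcal E_n(w_n,\psi_n)\to\sigma\int\nabla w\cdot\nabla\psi.\tag{6.1}$$

*Proof.* **Step 1: an upper bound.** Let $f$ be 1-Lipschitz, and let $K$ be a compact neighbourhood of its support. Apply Proposition 5.2, rescaled by (I5) to cover $K$. Almost surely, its conclusion holds for infinitely many $k$, each for infinitely many $n$.

By Vitali's covering lemma, choose disjoint discs $B(z_i,r_i/100)$ such that the discs $B(z_i,r_i/10)$ cover $K$. Let $\chi_i$ be the corresponding equilibrium potentials, and put
$$\rho=2\max_i r_i|\nabla\chi_i|,\qquad u(x)=\inf_y\big(f(\phi(y))+\operatorname{dist}_\rho(x,y)\big).$$

A path that starts in $B(z_i,r_i/10)$ and is stopped on leaving $B(z_i,r_i)$ has $\rho$-length at least $2r_i$, and changes $f$ by at most that amount. Steps starting outside $K$ do not change $f$. Cutting an arbitrary path into such pieces gives $|u-f\circ\phi|\le2\max r_i$. Also $|\nabla u|\le\rho$, so $\mathcal E_n(u)\le C\sum r_i^2$. Therefore
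$$F(f)\le C\operatorname{Lip}(f)^2\operatorname{Area}(\operatorname{supp}f).\tag{6.2}$$
The same construction shows that $F$ vanishes on smooth functions if every annulus has conductance $o(a_n)$.

**Step 2: linearity.** A bounded-energy sequence $u_n\to f$ is a recovery sequence exactly when $\mathcal E_n(u_n,w_n)\to0$ for every bounded-energy $w_n\to0$. For necessity, perturb $u_n$ by $tw_n$. For sufficiency, take $w_n$ to be the difference between $u_n$ and a recovery sequence.

Hence recovery sequences form a vector space, and $F$ is a quadratic form. Moreover $\mathcal E_n(u_n,w_n)\to F(f,g)$ whenever $u_n$ recovers $f$ and $w_n\to g$ with bounded energy.

**Step 3: a coefficient field.** Let $x_n,y_n$ recover test functions that equal the two coordinates on a large disc. For smooth $f$ supported in that disc, put $f_n=f(x_n,y_n)$ there and zero elsewhere. For bounded-energy $w_n\to0$, Taylor's formula and the product rule give
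$$\mathcal E_n(f_n,w_n)=\mathcal E_n(x_n,(\partial_xf)_nw_n)+\mathcal E_n(y_n,(\partial_yf)_nw_n)+o(1)\to0.$$
So $f_n$ recovers $f$. Thus $F(f)=\int\nabla f^{\mathsf T}d\Theta\,\nabla f$ for any weak limit $\Theta$ of the matrix energy measures of $(x_n,y_n)$.

Apply this to $j^{-1}\psi\sin(j\,e\cdot z)$ and $j^{-1}\psi\cos(j\,e\cdot z)$, add, and let $j\to\infty$. This recovers $\int\psi^2e^{\mathsf T}d\Theta\,e$ from $F$. So $\Theta$ is unique. By (6.2) it has a density $\Theta(z)$ bounded by a deterministic constant.

**Step 4: $\Theta$ is determined by the surface.** Partition time into intervals $I$ of rational length $\tau$. The pairs consisting of $F_I$ and the increments of $Z$ on $I$ are independent, being limits of functions of disjoint blocks. So, given $(h,\eta)$, the restrictions $\Theta|_{\Omega_I}$ are independent. The sets $\Omega_I$ cover Lebesgue-almost every point. Hence for each matrix entry and each test function $\psi$,
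$$\operatorname{Var}\Big(\int\psi\Theta\ \Big|\ h,\eta\Big)\le C_\psi\sum_I\operatorname{Area}(\Omega_I\cap\operatorname{supp}\psi)^2\longrightarrow0\quad(\tau\to0).$$

**Step 5: $\Theta$ is a constant scalar.** Using a regular conditional law, set $\Phi_\tau(\zeta,g)=\mathbb E[F_{[0,\tau]}(g)\mid Z|_{[0,\tau]}=\zeta]$. Step 4 and stationarity of the letters show that for $I=[t,t+\tau]$, a.s.
$$\int\nabla f^{\mathsf T}\Theta\nabla f=\Phi_\tau\big(Z_{t+\cdot}-Z_t,\ f\circ\eta(t+\cdot)\big)\quad\text{for all }f\in C_c^\infty(\Omega_I).\tag{6.3}$$
This also holds for a fixed irrational $t$: include that block in a further subsequential limit, which does not change the law of $(h,\eta,\Theta)$. By Fubini, a.s. (6.3) holds for a.e. $t$.

For a point $z$ hit only at time $t_z$, define $\widehat\Theta(z)$ as follows. Take the Lebesgue value at $z$ of the coefficient of the form on the right of (6.3). Average it over $t\in(t_z-\tau,t_z)$, and let $\tau\to0$. Use the value zero if any of these operations is undefined. Then $\widehat\Theta=\Theta$ almost everywhere.

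By (I4), $\widehat\Theta(z)$ depends only on the germs of $h$ and $h^{IG}$ at $z$. As a function of $(h,\eta)$, it commutes with translations and rotations.

Replace $h$ by a GFF in a disc centred at $z$. The joint germ $\sigma$-field is then trivial, and the law of $(h,\eta)$ is invariant under rotations about $z$. So $\widehat\Theta(z)=\sigma\,\mathrm{Id}$ for a deterministic $\sigma$ that does not depend on $z$. Absolute continuity transfers this to the cone for a.e. $z$.

Exchanging the two burger types exchanges $M$ and $M^*$ and reflects the surface. So the two graphs have the same $\sigma$.

Finally, mollification, lower semicontinuity and the triangle inequality for $\sqrt F$ extend the formula to $C_c\cap H^1$. To get (6.1), multiply $w_n$ by the recovery sequence of a smooth cutoff and use Step 2. ∎

## 7. Self-duality

We remain on the Skorokhod space of Section 6.

**Lemma 7.1.** *Let $w_n$ be functions on either graph in an open set $U$, with $a_nE(w_n;U)$ bounded.*

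*(a) If they are harmonic, they are asymptotically equicontinuous on compact subsets of $U$.*

*(b) If they converge locally uniformly to a continuous $w$, then $w\in H^1_{\rm loc}$ and*
$$\int_U|\nabla w|^2\le\sigma\liminf a_nE(w_n;U).$$

*Proof.* Let $f_n$ recover a smooth bump $f$ in the other graph. For $0<s<f(z)$, the edge boundary of $\{f_n>s\}$ contains a cut dual to a simple cycle $\Gamma_s$ surrounding a vertex near $z$. This cycle lies within $o(1)$ of $\{f=s\}$, and it winds around $z$ by Lemma 3.1. An edge $e$ belongs to $\Gamma_s$ for a set of levels $s$ of measure at most $|\nabla f_n(e^*)|$.

(a) Take $f$ supported in $U$, equal to one near $z$, and with arbitrarily small Dirichlet integral. By Cauchy–Schwarz, for some $s\in(1/4,3/4)$ the variation of $w_n$ on $\Gamma_s$ is at most
$$2\big(\mathcal E_n(f_n)\,a_nE(w_n;U)\big)^{1/2}.$$
The cycle surrounds a fixed neighbourhood of $z$. Apply the maximum principle.

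(b) Pass to a subsequence attaining the lower limit, along which the measures $a_n(\nabla w_n)^2$ converge to a measure $\pi$. Let $Q=[s_1,s_2]\times[t_1,t_2]\subset U$ be a rectangle, in any orthonormal coordinates with $s_1>0$. Choose $f$ equal to the first coordinate near $Q$, with convex closed level curves for $s\in[s_1,s_2]$.

Each $\Gamma_s$ contains a subpath that follows the segment from $(s,t_1)$ to $(s,t_2)$. Integrating in $s$ and using Cauchy–Schwarz gives
$$\Big|\int_{s_1}^{s_2}(w(s,t_2)-w(s,t_1))\,ds\Big|^2\le\sigma\operatorname{Area}(Q)\,\pi(Q).$$
The integral, divided by $\operatorname{Area}(Q)$, is a directional derivative of the moving average of $w$ over $Q$. Shrinking $Q$ yields $(\partial_ew)^2dz\le\sigma\pi$ for every unit vector $e$. Take the supremum over a countable dense set of $e$. ∎

**Conjugates.** Fix an annulus. Let $\chi_n$ be its equilibrium potential in $M$, and let $K_n=E(\chi_n)$ be its conductance. By Lemma 3.1, on each disc compactly contained in the annulus, the rotated gradient of $\chi_n$ is the gradient of a harmonic function $\chi_n^*$ on $M^*$. Along a dual closed walk that follows the middle circle once, the increments of $\chi_n^*$ sum to the total current:
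$$\text{period of }\chi_n^*=\pm K_n.\tag{7.1}$$

**Proposition 7.2.** $\sup_m a(m)<\infty$.

*Proof.* Suppose not. Choose $n\to\infty$ with $a_n:=a(n)=\max_{m\le n}a(m)\to\infty$. Along a subsequence, one fixed shape satisfies
$$\mathbb P(\text{the blocks conform and }Y>a_n/2)>\epsilon_*.\tag{7.2}$$
Place it as a bridge of mesh one, with $I$ before $I'$, and apply Section 6. We will show that $Y/a_n\to0$ a.s. on the event that this bridge is valid. The probability that it conforms without being valid has upper limit below $\epsilon_*/2$, so this contradicts (7.2).

**Step 1: $\sigma=0$.** Suppose $\sigma>0$. By the remark after (6.2), some annulus has $K_n/a_n$ bounded below along a subsequence. The local functions $w_n=\chi_n^*/K_n$ have energy at most $1/K_n=O(1/a_n)$.

Cover the middle circle by finitely many discs. By Lemma 7.1, after subtracting constants, the $w_n$ converge on each disc along a subsequence to some $w\in C\cap H^1_{\rm loc}$. Since $a_n\to\infty$, both $\mathcal E_n(w_n)$ and $\mathcal E_n(w_n^2)$ tend to zero locally. By (6.1), both $w$ and $w^2$ are harmonic, so $w$ is constant on each disc. But the period of $w_n$ is $\pm1$, a contradiction.

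**Step 2: connections inside a domain are cheap.** Let $O$ be connected and open, let $K\subset O$ be compact, and let $d>0$. We claim that, uniformly in weights with $\|\rho\|\le1$, any two connected subgraphs in $K$ of diameter at least $d$ are joined in a fixed compact subset of $O$ by a path of length $o(\sqrt{a_n})$.

Since $\sigma=0$, the level-set argument of Lemma 7.1 gives, in any fixed thin annulus, a surrounding cycle of length $o(\sqrt{a_n})$. Cover $K$ by a finite connected family of equal discs, compactly contained in $O$ and of diameter less than $d$. Take one such cycle near each boundary circle. By Lemma 3.1, the cycles of overlapping discs intersect, and each of the two subgraphs meets one of the cycles. This proves the claim.

**Step 3: the seam has many parallel crossings.** Assume that the bridge is valid. Take any sequence of environments, anchors and weights with $\|\rho\|\le1$. Pass to a subsequence on which, say, at least $\sqrt n/2$ of the matches between $J$ and $J'$ involve hamburgers.

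Let $s(x)$ be the first passage time of $L$ to depth $x$ backward from $\max I$. Let $t(x)$ be the corresponding time forward from $\min I'$. In any environment, matched letters have equal heights. Within each block, the increments of the height differ from the own path by $o(\sqrt n)$.

So along a further subsequence there are a shift $\theta$ and an open interval $H$ with the following property. For $x\in H$ we have $s(x)\in J$ and $t(x+\theta)\in J'$, and the hamburger at depth $x\sqrt n$ is matched at depth $(x+\theta+o(1))\sqrt n$.

Whatever $\theta$ is, Lemma 4.1 gives $x\in H$ such that scales of density at least $0.8$ are available both backward at $x$ and forward at $x+\theta$. For each large such $j$, round the two sockets to mesh $\delta=\delta_14^{-j}$. This gives a valid bridge with $I_j\subset J$ and $I_j'\subset J'$. Its ports have at least $(2\sqrt\delta-o(1))\sqrt n$ matches. So our environments are eventually environments for this small bridge.

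These small bridges are disjoint and nested. Those of mesh at most $\tau$ lie within $\tau/\delta_1^2$ of $s(x)$ and $t(x+\theta)$. Hence, starting from any index, the first $k$ of them are $N$-admissible for all large $k$.

On our Skorokhod space, each bridge is eventually bad or eventually not bad. By Lemma 5.1, Fatou's lemma and Borel–Cantelli, a.s. for all large $k$, no admissible family of $k$ bridges is eventually bad. This event does not involve $\theta$ or $x$. So infinitely many of our small bridges eventually have $Y\le a_n$.

Fix $m_0$ of them. Each edge belongs to at most two of their bridge graphs. So one of them has a path from $V(A_j)$ to $V(A_j')$ of length at most $(2a_n/m_0)^{1/2}$.

By validity, $\eta(A_j)$ and $\eta(A)$ lie in the same component $O$ of $\Omega_I$. On compact subsets of $O$, all vertices are interior to the block, so every environment agrees there with the actual map. Both the path just found and the given anchor contain connected pieces in a fixed compact subset of $O$, with diameter bounded below. Step 2 joins these pieces at cost $o(\sqrt{a_n})$. The same holds in $I'$.

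Since $m_0$ is arbitrary, $Y/a_n\to0$. ∎

From now on, take $a_n=1$ in Section 6.

**Proposition 7.3.** *We have $\sigma=1$, and Theorem A(1) and A(3) hold.*

*Proof.* Lemma 7.1(b), applied to a recovery sequence, gives $\sigma^2\ge1$.

Let $D_n\to D$ be discs or annuli, and let $g\in C_c^\infty$. Let $u_n$ be harmonic in $D_n$ and equal to a recovery sequence of $g$ elsewhere. Its energy is bounded. By Lemma 7.1 and (6.1), it has subsequential limits inside $D$, and they are harmonic.

At a point $z\in\partial D$, the cycles in the proof of Lemma 7.1(a) contain vertices outside $D_n$. So the maximum principle shows that $u_n$ is close to $g(z)$ near $z$. Thus $u_n$ converges uniformly to the solution of the continuum Dirichlet problem.

Consequently, exit distributions from discs converge, uniformly in the starting vertex. So the positions of the walk at the successive times when it has moved distance $\delta$ converge to those of Brownian motion. Letting $\delta\to0$ proves A(1).

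Next, suppose that harmonic functions $u_n$ of bounded energy converge locally uniformly to $u$. Write $\bar\psi_n(e)$ for the average of $\psi_n$ at the endpoints of $e$. The discrete product rule and (6.1) give
$$\sum_e\bar\psi_n(\nabla u_n)^2=-\tfrac12E(u_n^2,\psi_n)\to\sigma\int\psi|\nabla u|^2.\tag{7.3}$$

Now $\chi_n$ converges to the radial potential $\chi$. By $\Gamma$-convergence, $K_n\to\sigma K$, where $K=2\pi/\log(r'/r)$. Along a subsequence, $\chi_n^*$ converges locally, modulo constants, to a harmonic function $w$. Since $\chi_n$ and $\chi_n^*$ have the same energy measure, (7.3) gives $|\nabla w|=|\nabla\chi|$. By (7.1),
$$\sigma K\le\oint|\nabla w|=\oint|\nabla\chi|=K.$$
So $\sigma=1$, and A(3) follows. ∎

## 8. There are no traps

To identify the clock we must also control intermediate scales. This needs a coupling with some polynomial rate.

**Lemma 8.1.** *One word can be coupled with one surface so that, for all $n$, after rescaling time $n$ to time one by (I5), $\mathbb P(\mathcal A_n(n^{-c}))\ge1-Cn^{-c}$.*

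*Proof.* Let $D_b$ be the displacement of the own path of a block of dyadic length $b$. Symmetry gives $\mathbb EW_b=0$. By (I1), $\|W_b-D_b\|_4\le Cb^\nu$ and $\|D_b\|_4\le C\sqrt b$.

Also, $D_{2b}$ is the sum of two independent copies of $D_b$, up to an $L^2$ error $Cb^\nu$. Summing the resulting errors over dyadic scales gives
$$\operatorname{Cov}(D_b)/b=\operatorname{Cov}(Z_1)+O(b^{\nu-1/2}).$$
Split a block of length $m$ into about $m^{c_1}$ blocks, with $c_1$ small. The multivariate Berry–Esseen theorem shows that the law of $D_m/\sqrt m$ is within Prokhorov distance $Cm^{-c_2}$ of that of $Z_1$.

Split each interval $\pm[2^j,2^{j+1}]$ into about $2^{c_3j}$ blocks, with $c_3$ much smaller than $c_2$. Couple each block independently with a Brownian segment, matching displacements to the accuracy just obtained. Bound the oscillations within blocks, and on $[-\sqrt n,\sqrt n]$, by (I1). This gives $\sup_{|t|\le n}|W_t-Z_t|\le n^{1/2-c}$ outside probability $Cn^{-c}$.

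It remains to bound $\omega$ in Section 3. With polynomially high probability we may take $T=n^{c'}$, with $c'$ arbitrarily small, and $20\Delta\le\delta=n^{-c}$.

Suppose $d_L(s,t)\le\delta$. Consider the times in $[s,t]$ that are running minima of $L$ seen from $s$ or from $t$. Their image is connected and contains $\eta(s)$ and $\eta(t)$. If these times meet 100 intervals of the $\delta$-grid, then, from some grid time and for some $y\in\delta\mathbb Z$, $L$ makes ten successive visits to $[y,y+2\delta]$, each followed by time $\delta$ spent above $y$.

By the strong Markov property, this has probability at most $(C\sqrt\delta)^{10}$. A union bound over grid times and levels $|y|\le T$ rules it out with polynomially high probability. The same holds for $R$. Now (I5) gives $\omega\le100T^C\delta^c$. ∎

Below, Green functions are inverses of the graph Laplacian. Thus the expected number of visits to $y$ from $x$ is $G(x,y)\deg y$.

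**Proposition 8.2.** *Let $G^n$ be the Green function killed on $\{v(i):|i|>n\}$. The variables $n^{-1}\sum_iG^n(v(0),v(i))^2$ are tight.*

*Proof.* Use the coupling of Lemma 8.1 at scale $n$. By domain monotonicity and a bounded change of scale, it suffices to treat the Green function $g=G(v(0),\cdot)$ killed on a simple cycle that follows the circle of radius $1/3$. Extend $g$ by zero outside the cycle.

Choose $b_*$ with $4^{-b_*}n\asymp n^{1/10}$, and put $k_b=\lceil K\log(b+2)\rceil$. For each integer $0\le b\le b_*$, rescale by (I5) with parameter $b$, and require:

- the event of Lemma 8.1 at scale $4^{-b}n$;
- the conclusion of Proposition 5.2 with $k=k_b$, where conductances are now bounded by a constant;
- $\eta^{-1}(B(0,3\varrho_b))\subset[-4^{k_b-b},4^{k_b-b}]$;
- $\varrho_{b+1}/\varrho_b\ge100\cdot8^{-k_b}$.

The total failure probability is at most $\sum_bCe^{-ck_b}+o(1)$, which is small for large $K$.

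For $t>0$ we have $E(g\wedge t)\le E(g,g\wedge t)\le t$. Let $w$ satisfy $\varrho_{b+1}/2\le|w|\le\varrho_b/2$. The level-set argument, applied to the dual potential from Proposition 5.2, gives a cycle on which $g\wedge t$ oscillates by at most $C\sqrt t$. This cycle surrounds $B(w,8^{-6k_b}\varrho_b/20)$ but not the root.

The maximum principle gives the same oscillation bound inside the cycle. (If the inside meets the killed region, so does the cycle, since that region is connected and infinite.)

Chain these discs along a radial segment from $|w|=1/2$, where $g=0$. For $|\phi(y)|\ge\varrho_{b+1}/2$ we obtain $g(y)\wedge t\le(b+2)^{CK}\sqrt t$. Taking $t=g(y)$ gives
$$g(y)\le(b+2)^{2CK}.$$
At most $3\cdot4^{k_b-b}n$ indices $i$ have $v(i)$ in $B(0,\varrho_b/2)$. So the vertices outside $B(0,\varrho_{b_*}/2)$ contribute at most $\sum_b4^{-b}(b+2)^{C'K}<\infty$.

The remaining vertices are visited only at times $|i|<n^{1/9}$. They are within graph distance $3n^{1/9}$ of $v(\lceil n^{1/9}\rceil)$, where $g$ is at most polylogarithmic. Since $|\nabla g|\le1$, they contribute $O(n^{1/3-1})$. ∎

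## 9. End of the proofs

### Proof of Theorem A(2)

Fix $\Lambda$, and let $G$ be the Green function killed outside $B(0,2\Lambda)$. Let $\mu_n=n^{-1}\sum_i\delta_{v(i)}$, restricted to this disc. Its image converges to $\mu$ there. Call $y$ *$K$-regular* if $\int G(y,\cdot)^2d\mu_n\le K$.

Apply Proposition 8.2, stationarity of the word and domain monotonicity. After including countably many further variables in the Skorokhod representation, we may assume the following a.s.

- The root is $K_0$-regular for all $n$, for some finite random $K_0$.
- The $\mu_n$-mass of the vertices that are not $K$-regular tends to zero as $n\to\infty$ and then $K\to\infty$.

Let $\nu_n$ be the restriction of $\mu_n$ to $K$-regular vertices. By Cauchy–Schwarz, the expected time spent at the other vertices before killing, divided by $n$, is at most $(K_0\|\mu_n-\nu_n\|)^{1/2}$. This is negligible for large $K$.

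For every disc $B$,
$$\sup G(\mathbf 1_B\nu_n)\le(K\mu_n(B))^{1/2}.\tag{9.1}$$
This holds on the support of the measure by Cauchy–Schwarz, and elsewhere by the maximum principle.

So $U_n=G\nu_n$ is bounded and has bounded energy. On a small disc it is a harmonic function of bounded energy plus a uniformly small error. By Lemma 7.1, along a subsequence $U_n\to U$ locally uniformly and $\nu_n\to\nu\le\mu$. By (6.1), $-\Delta U=\nu$.

Let $T_j$ be the successive times at which the embedded walk has moved distance $\delta$, continued until its position at such a time is outside $B(0,\Lambda)$. Let $\mathcal T_j$ be $1/n$ times the time spent at regular vertices in $[T_j,T_{j+1})$. Given $S_{T_j}=x$, its mean is
$$m_n(x)=U_n(x)-\mathbb E_xU_n(S_{T_1}).$$
By Proposition 7.3, this converges uniformly to
$$m(z)=\int G_{B(z,\delta)}(z,w)\,d\nu(w),$$
where the kernel is the Green function of $-\Delta$. This is the corresponding mean for the additive functional of $\nu$ along Brownian motion with generator $\Delta$.

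Put $s_\delta=(K\sup_z\mu(B(z,2\delta)))^{1/2}$, with the supremum over $B(0,2\Lambda)$. The Markov property and (9.1) give
$$\mathbb E_x\mathcal T_0^2\le(2s_\delta+o(1))\,m_n(x).$$
So the martingale $\sum_j(\mathcal T_j-m_n(S_{T_j}))$ has variance at most $(2s_\delta+o(1))\sup U_n$. The same estimate holds in the continuum.

The positions at the times $T_j$ converge in law. By Doob's inequality, these positions and the regular-time clock converge jointly to their continuum counterparts, up to an error that vanishes as $\delta\to0$ for fixed $K$.

The continuum clocks of $\mu$ and $\nu$ differ in expectation by at most $\int G_{B(0,2\Lambda)}(0,w)\,d(\mu-\nu)$. This tends to zero as $K\to\infty$, because the mass of $\mu-\nu$ does, and $\log|w|$ is locally $\mu$-integrable by (I5).

Choose $K$ large, then $\delta$ small, then $n$ large. The walk can then be coupled with Brownian motion of generator $\Delta$, time-changed by $\mu$, so that the positions and times of their successive $\delta$-moves are uniformly close. The latter process is $(\mathcal B_{2t})$. It is continuous, so the two paths are uniformly close until they leave the disc. Letting $\Lambda\to\infty$ finishes the proof. ∎

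### Proof of Theorem B

Pass to a subsequence on which the hypothesis and Theorem A(1) hold a.s. By Lemma 3.1(c), $C_n$ eventually surrounds the vertices in any compact subset of $D$, and none at a fixed positive distance from $\overline D$.

Brownian motion leaves the closure of a Jordan domain immediately after hitting its boundary. Indeed, it makes arbitrarily small loops around the hitting point, and these meet the exterior.

Let $x_n$ be enclosed by or on $C_n$, with $\phi_n(x_n)\to z\in\overline D$. By Theorem A(1), the point where the walk from $x_n$ hits $C_n$ converges in law to the Brownian exit point of $D$ from $z$. Since the limiting boundary curve is simple, the parameter of the hitting point converges as well.

Harmonic measure from $0$ has no atoms, and $\Psi$ sends it to the uniform measure. So the boundary values of $\Psi_n$ converge uniformly to those of $\Psi$. Taking expectations at the hitting time gives $\Psi_n(x_n)\to\Psi(z)$. Compactness gives uniform convergence. The statement about measures follows from Lemma 3.1(a).

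Finally, suitable cycles exist when $D$ is a disc. Lemma 3.1(b) gives closed walks that converge uniformly to the parametrized circle. A vertex can repeat only at cyclically nearby parameters. Successively erasing these short loops leaves simple cycles with the same limit. ∎
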